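\documentclass[12pt,leqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\kk}{{\bf k}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ad}{\mathbb A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Inj}{{\rm Inj}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\In}{{\rm In}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
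\newtheorem{defn}[thm]{Definition}
\newtheorem{sub}[thm]{}

\begin{document}

\title{Configuration spaces determine the little discs operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the little $n$-discs operad $E_n$ as a module over a category of trees and prove, for $n\geq 3$, that this structure is determined by the configuration spaces of $\R^n$ and the maps which forget points. Given a reduced operad $\cP$, every homotopy coherent family of maps $\cP(S)\to E_n(S)$ which commutes with forgetting inputs, and is onto on $\pi_{n-1}$ in arity two, extends to a map of operads, uniquely up to a contractible choice. It follows that the homotopy automorphisms of $E_n$ are those of the diagram of configuration spaces, and that this diagram carries only one operad structure. No localization or completion is needed.
\end{abstract}
\maketitle

\section*{Introduction}

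An operad is a species together with composition maps. Following Ginzburg and Kapranov \cite{GK}, M. Livernet regards these maps as a left module structure over the category $\cT_I$ of trees with leaves $I$. She proves in \cite{Liv} that this category is Koszul, and that its minimal resolution describes operads up to homotopy. In particular, to turn a map of species into a map of operads up to homotopy, one has to supply a higher homotopy for every tree. For the little discs operad $E_n$ the resulting spaces of maps are of special interest. They give the Grothendieck--Teichm\"uller group for $n=2$ after rationalization or completion \cite{Fr,Hor}, they are described rationally by Kontsevich's graph complexes \cite{FTW}, and they govern spaces of smooth embeddings \cite{BW}.

\medskip

We show here that for $E_n$, $n\geq3$, all these higher homotopies exist and are unique, as soon as one remembers how to forget points. If an operad $\cP$ is {\sl reduced}, meaning that $\cP(0)$ and $\cP(1)$ are points, then $S\mapsto\cP(S)$ is a presheaf on the category $\Inj$ of finite sets and injections. We call such a presheaf a {\sl species with restrictions}; it is a $\Lambda$-sequence in the terminology of \cite{Fr}. The one underlying $E_n$ is $S\mapsto \Conf_S(\R^n)$, the space of injections $S\to\R^n$. Our main theorem \ref{T:main} says that the forgetful map between derived mapping spaces
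$$\Map_{\Op}(\cP,E_n)\longrightarrow\Map_{\Inj}(\cP,\Conf(\R^n))$$
has a contractible homotopy fibre over every $f$ such that the composite of $f$ with some map $S^{n-1}\to\cP(2)$ has degree $\pm1$. Here $\cP$ is any reduced topological operad. Two consequences are the weak equivalence
$$\Aut_{\Op}(E_n)\simeq\Aut_{\Inj}(\Conf(\R^n))$$
of spaces of homotopy automorphisms, and the uniqueness of the operad structure on configuration spaces. The same statements hold for the rationalization of $E_n$.

\medskip

The closest earlier results are of three kinds. B. Fresse and T. Willwacher \cite{FW} characterize $E_n$ rationally by its cohomology Hopf cooperad, with an extra symmetry assumption when $4$ divides $n$. Our uniqueness statement is integral and starts from the spaces, with no composition given. P. Boavida de Brito and M. Weiss \cite{BW} recover maps of little discs operads from configuration categories, whose morphisms record both the forgetting of points and their collisions. For automorphisms, our theorem says that the collisions can be dropped. Finally, in dimension two it is known that automorphisms of mapping class groups and braid groups are geometric \cite{Iv}, and that the Grothendieck--Teichm\"uller group can be read off from a single profinite configuration space group \cite{HMM}. To our knowledge no analogue in higher dimensions was known. We do not treat $n=2$, nor maps which vanish on $\pi_{n-1}$, such as $E_m\to E_n$ for $m<n$.

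\medskip

The idea of the proof comes from the two-dimensional case, where a curve is recognized by the Dehn twists around it. We surround a cluster of points by auxiliary points moving on concentric spheres, which we call collars. The collars act freely on the homology classes that could break the cluster apart. A Koszul complex then pushes every obstruction into arbitrarily high cohomological degree, so that it vanishes. The passage from vanishing $\Ext$ groups to a contractible space of sections follows the pattern of H. Miller's proof of the Sullivan conjecture \cite{Mil}, with the theorems of Sullivan and Mandell in place of the unstable Adams spectral sequence.

\medskip

Section 1 expresses maps of operads by means of forests and reduces the problem to one forest at a time. Section 2 contains the freeness statement (proposition \ref{P:collar}). Section 3 gives two criteria for a homotopy limit to be trivial. The main theorem and its consequences are proved in section 4.

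\medskip

\noindent{\bf Notation.} Throughout, $n\geq3$ and $\kk$ is a field. Mapping spaces, fibres, limits and colimits are derived, and we use the language of $\infty$-categories \cite{Lur}. The derived category of $\kk$ is $D(\kk)$. Commutators and tensor products of algebras are graded. As a model of $E_n$ we take the Fulton--MacPherson operad \cite{GJ,Sal}. It is reduced, and the natural map $\Conf_S(\R^n)\to E_n(S)$ is a weak equivalence. We write $E_n^\Q$ for a reduced operad obtained from $E_n$ by rationalization \cite{Fr}.

\section{Operads as presheaves on forests}

\subsection{The category of forests $\cF$}

\begin{defn}
A {\sl forest} is a finite poset in which the elements above any given element form a chain. A morphism of forests is an order-preserving map which sends incomparable pairs to incomparable pairs. We denote this category by $\cF$. The antichains form a full subcategory $\Inj$.

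Let $F^+=F\sqcup\{\infty\}$ be obtained by adding a greatest element. For $v\in F^+$, let $\In(v)$ be the set of elements covered by $v$. They are the {\sl children} of $v$, and $v$ is their {\sl parent}. For a reduced operad $\cP$ we put
$$\cP(F)=\prod_{v\in F^+}\cP(\In(v)).$$
\end{defn}

By composing and forgetting inputs, a point of $\cP(F)$ assigns an operation in $\cP(C)$ to every antichain $C\subset F$. This makes $\cP$ a presheaf on $\cF$, whose restriction to $\Inj$ is the underlying species with restrictions. Deleting a minimal element of $F$ forgets an input, and deleting any other element is a partial composition.

\begin{lem}\label{L:nerve}
For reduced operads $\cP$ and $\cQ$, the map $\Map_\Op(\cP,\cQ)\to\Map_\cF(\cP,\cQ)$ is a weak equivalence.
\end{lem}

\begin{proof}
By the theorem of Cisinski and Moerdijk \cite{CM} (see \cite[section 7]{BW} for this form), $\Map_\Op(\cP,\cQ)$ is the space of maps between the dendroidal nerves, as presheaves on the dendroidal category $\Omega$.

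The closed trees form a full subcategory of $\Omega$. Passing to posets of edges identifies it with the category $\cF_0\subset\cF$ of forests having a greatest element. Its inclusion has a left adjoint, which caps every leaf with a nullary vertex \cite{Moe}. Since $\cP(0)$ and $\cQ(0)$ are points, both nerves are pulled back along this reflection. So we may replace $\Omega$ by $\cF_0$.

The presheaves $\cP,\cQ$ on $\cF$ are the pullbacks of the nerves along $(-)^+:\cF\to\cF_0$. The inclusions $F\subset F^+$ form a natural transformation from the identity to $(-)^+$, both on $\cF$ and on $\cF_0$. Since $\cP(1)$ and $\cQ(1)$ are points, it induces isomorphisms on all four presheaves. Therefore restriction along $(-)^+$ and restriction along $\cF_0\subset\cF$ are homotopy inverse on the mapping spaces in question.
\end{proof}

\subsection{Forests with points}

\begin{defn}
An object $(\Pi,S)$ of the category $\cT$ is a forest $\Pi\sqcup S$ in which the elements of $S$ are minimal. We call the elements of $S$ {\sl points} and those of $\Pi$ {\sl discs}. Morphisms are the morphisms of forests sending points to points and discs to discs. We write $\cP(\Pi,S)=\cP(\Pi\sqcup S)$.
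\end{defn}

A reduced $I$-tree is such an object, with $S=I$ and $\Pi$ its set of internal edges. In this way $\cT$ contains the opposite of the category $\cT_I$ of \cite{Liv}, and the presheaf $\cP$ restricts to the left $\cT_I$-module associated to the operad. The new feature of $\cT$ is that the set of leaves varies.

The functor $\cT\to\cF$, $(\Pi,S)\mapsto\Pi$, is a cartesian fibration. The pullback of $(\Pi',S)$ along $u:\Pi\to\Pi'$ is $(\Pi,S)$, where $s<e$ if and only if $s<u(e)$. The fibre $\cT_{\Pi'}$ is the category of finite sets over $(\Pi')^+$ and injections.

\begin{defn}
Let $f\in\Map_\Inj(\cP,\cQ)$ and let $u:\Pi\to\Pi'$ be a morphism of forests. We denote by $\Lift(f,u)$ the space of lifts of
$$\cP(\Pi',S)\longrightarrow\cP(S)\stackrel{f}{\longrightarrow}\cQ(S)$$
through $\cQ(\Pi,S)\to\cQ(S)$, in presheaves on $\cT_{\Pi'}$.
\end{defn}

\begin{prop}\label{P:reduction}
Let $W$ be a union of components of $\Map_\Inj(\cP,\cQ)$. If $\Lift(f,u)$ is contractible for all $f\in W$ and all $u$, then $\Map_\Op(\cP,\cQ)\to\Map_\Inj(\cP,\cQ)$ has contractible fibres over $W$.
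\end{prop}

\begin{proof}
Let $\rho:\Map_\cT(\cP,\cQ)\to\Map_\Inj(\cP,\cQ)$ be the restriction along $S\mapsto(\emptyset,S)$. This functor is left adjoint to $(\Pi,S)\mapsto S$. Hence the fibre of $\rho$ over $f$ is the space of lifts of $\cP(\Pi,S)\to\cP(S)\to\cQ(S)$ through $\cQ(\Pi,S)$, in presheaves on $\cT$.

Let $\cE\to\cT^{op}$ be the left fibration classified by $\cP$. Its objects are triples $(\Pi,S,x)$ with $x\in\cP(\Pi,S)$. The space of lifts is $\lim_\cE\Phi$, where $\Phi(\Pi,S,x)$ is the fibre of $\cQ(\Pi,S)\to\cQ(S)$ over $f(x|_S)$.

The composite $\cE\to\cF^{op}$ is a cocartesian fibration. By \cite[theorem 1.1]{GHN}, $\cE$ is therefore the colimit, over the twisted arrow category of $\cF$, of the categories $\cE_{\Pi'}\times(\cF^{op})_{\Pi/}$, one for each $u:\Pi\to\Pi'$. A limit of spaces is a space of sections, so $\lim_\cE\Phi$ is a limit of the limits of $\Phi$ over these categories. Since $(\cF^{op})_{\Pi/}$ has an initial object, the term indexed by $u$ is $\Lift(f,u)$. Thus $\rho$ is a weak equivalence over $W$.

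It remains to compare $\cT$ and $\cF$. Let $j(\Pi,S)=\Pi\sqcup S$ and $a(\Pi)=(\Pi,\emptyset)$, so that $a^*j^*={\rm id}$. Let $\rho':\Map_\cF(\cP,\cQ)\to\Map_\Inj(\cP,\cQ)$ be the restriction. Then $\rho'=\rho j^*$. For a set $S$, let $(S,S)$ be the object with one point under each disc. The natural morphisms $(S,\emptyset)\to(S,S)\leftarrow(\emptyset,S)$ induce the identity of $\cP(S)$ and of $\cQ(S)$. So $\rho'a^*\simeq\rho$. It follows that, over $W$, the map $a^*\rho^{-1}$ is a two-sided homotopy inverse of $\rho'$. We conclude by lemma \ref{L:nerve}.
\end{proof}

\section{Collars act freely}

\subsection{The Pontryagin algebra of configuration spaces}

Let $U(S)=H_*(\Omega E_n(S);\kk)$. The space $E_n(S)$ is $(n-2)$-connected, and the projections to the spheres $E_n(\{i,j\})$ identify $\pi_{n-1}E_n(S)$ with a sum of copies of $\Z$, one for each pair. This gives primitive elements $t_{ij}=(-1)^nt_{ji}$ of degree $n-2$ in $U(S)$. We use the following description, due to Cohen and Gitler \cite{CG} and to Fadell and Husseini \cite{FH}.

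The algebra $U(S)$ is generated by the $t_{ij}$, with relations
\begin{equation}\label{E:rel}
[t_{ij},t_{kl}]=0,\qquad [t_{ij},t_{ik}+t_{jk}]=0
\end{equation}
for distinct indices. Given a total order on $S$, the elements $t_{cy}$ with $c<y$ generate a free associative algebra $T_y$, and the product $\bigotimes_yT_y\to U(S)$, taken in increasing order, is bijective.

The relations imply
\begin{equation}\label{E:act}
[t_{ij},t_{iy}]=[t_{iy},t_{jy}].
\end{equation}
In particular the commutator with $t_{ij}$ preserves $T_y$ when $i,j<y$.

\subsection{The fibre of a partial composition}

Let $A\neq\emptyset$ and $B$ be disjoint finite sets. We denote by $\Phi(A,B)$ the fibre of the partial composition
$$\gamma:E_n(B\sqcup\{*\})\times E_n(A)\longrightarrow E_n(A\sqcup B).$$
It is a fibre of a map of simply connected spaces of finite type, so it is connected, nilpotent and of finite type. On loop space homology, $\gamma$ induces the map of algebras
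$$Z(A,B):=U(B\sqcup\{*\})\otimes U(A)\longrightarrow U(A\sqcup B)$$
which sends $t_{*y}$ to $\sum_{a\in A}t_{ay}$ and keeps the other generators. We put
$$L(A,B)=U(A\sqcup B)\otimes_{Z(A,B)}\kk,$$
and we write $\overline L(A,B)$ for its part of positive degree.

Order $A\sqcup B$ so that $A$ comes first, and write $B=\{y_1<\dots<y_r\}$. For $y\in B$, call $\sum_{a\in A}t_{ay}$ and the $t_{y'y}$, for $y'<y$ in $B$, the {\sl outer letters}. Complete them in any way to a basis of the space of generators of $T_y$. The elements of this basis are the {\sl letters}. Let $T'_y\subset T_y$ be the subalgebra generated by the outer letters. Let $\cL_y\subset T_y$ be spanned by the empty word and the words whose last letter is not outer.

\begin{lem}\label{L:fibre}
The product map
$$\cL_{y_1}\otimes\dots\otimes\cL_{y_r}\otimes Z(A,B)\longrightarrow U(A\sqcup B)$$
is bijective. Moreover $H_*(\Phi(A,B);\kk)\cong L(A,B)$ as left $U(A\sqcup B)$-modules, compatibly with forgetting points of $A$.
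\end{lem}

\begin{proof}
We have $T_y=\cL_y\otimes T'_y$, and the Hilbert series of $Z(A,B)$ is that of $U(A)\otimes\bigotimes_yT'_y$. So the source and the target have the same Hilbert series, and it is enough to prove surjectivity.

We argue by induction on $r$, the case $r=0$ being clear. Let $B'=B\setminus\{y_r\}$, let $Z'$ be the image of $Z(A,B')$, and put $\cL'=\cL_{y_1}\cdots\cL_{y_{r-1}}$. Commutators with the generators of $Z'$ preserve $T_{y_r}$, so $Z'T_{y_r}=T_{y_r}Z'$. Hence
$$U(A\sqcup B)=U(A\sqcup B')\,T_{y_r}=\cL'Z'T_{y_r}=\cL'\cL_{y_r}T'_{y_r}Z',$$
and $T'_{y_r}Z'$ lies in the image of $Z(A,B)$.

The fibre of $\gamma$ is the space of homotopy orbits of the loop group of its source acting on the loop group of its target. The bar spectral sequence for its homology starts with $\Tor^{Z(A,B)}(U(A\sqcup B),\kk)$. By the first statement this is $L(A,B)$, concentrated in $\Tor_0$. The spectral sequence is natural and compatible with the left action.
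\end{proof}

Thus $L(A,B)$ has a basis of {\sl monomials} $\lambda_{y_1}\cdots\lambda_{y_r}$, where $\lambda_y$ is a word in $\cL_y$.

\subsection{The action of the collars}

Fix $s\geq1$ and let $A^+=A\sqcup\{z_1,\dots,z_{s+1}\}$. For $1\leq l\leq s$, the $l$-th {\sl collar} is the element
$$J_l=\sum_{c\in A\sqcup\{z_1,\dots,z_{l-1}\}}t_{cz_l}\ \in\ U(A^+).$$
It represents the motion of $z_l$ on a sphere enclosing $A$ and $z_1,\dots,z_{l-1}$. By (\ref{E:rel}), distinct collars commute in the graded sense. So $L(A^+,B)$ is a module over
$$R_s=\kk[J_1]\otimes\dots\otimes\kk[J_s].$$

\begin{prop}\label{P:collar}
There is a graded subspace $L^\loc\subset L(A^+,B)$, containing $1$, with the following properties.
\begin{enumerate}
\item It is stable under $J_1,\dots,J_s$, and it is annihilated by $t_{aa'}$ for $a,a'\in A$.
\item The forgetful map $L(A^+,B)\to L(A,B)$ kills its elements of positive degree.
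\item The quotient $L(A^+,B)/L^\loc$ is a free $R_s$-module.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $a_0\in A$. For $y\in B$, write $x_c=t_{cy}$ and
$$w_l=\sum_{a\in A}x_a+x_{z_1}+\dots+x_{z_l},\qquad 0\leq l\leq s+1.$$
We apply lemma \ref{L:fibre} to $(A^+,B)$ with the following letters, and we give each of them a level:
\begin{itemize}
\item the {\sl inner letters} $x_a$, for $a\in A\setminus\{a_0\}$, of level $0$;
\item the letters $w_l$, for $0\leq l\leq s$, of level $l$;
\item the outer letters $w_{s+1}$ and $x_{y'}$, of level $s+1$.
\end{itemize}
Let $L^\loc$ be spanned by the monomials containing no inner letter.

An element of $U(A^+)$ of degree $n-2$ lies in $Z(A^+,B)$, so it acts on a monomial by the commutator. For $a,a'\in A$, the element $t_{aa'}$ commutes with all letters that are not inner. By (\ref{E:rel}) and (\ref{E:act}), the collar $J_l$ commutes with the letters of level $\geq l$, and
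$$[J_l,v]=[v,w_l-w_{l-1}]\quad\text{for every letter $v$ of level $<l$}.$$
Call {\sl $l$-run} a maximal block of consecutive letters of level $<l$ in one of the words $\lambda_y$. Inside an $l$-run the insertions cancel in pairs. Therefore $J_l$ acts on a monomial by inserting $\pm(w_l-w_{l-1})$ at each of the two ends of each $l$-run, and summing the results. As $l\leq s$, the resulting words still lie in the spaces $\cL_y$. The number of inner letters is unchanged. This proves (1).

The forgetful map sends every letter that is not inner to an element of $Z(A,B)$ of positive degree. This proves (2).

For (3), let $m$ be a monomial containing an inner letter. Take the first word $\lambda_y$ of $m$ which contains one, and let $u$ be the part of $\lambda_y$ preceding its first inner letter. Write
$$u=u_su_{s-1}\cdots u_0,$$
where, for $1\leq l\leq s$, the word $u_{l-1}\cdots u_0$ is the longest suffix of $u$ made of letters of level $<l$. Put
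$$d(m)=(|u_0|,\dots,|u_{s-1}|)\in\mathbb N^s,$$
where $|u_i|$ is the length of $u_i$, and order $\mathbb N^s$ lexicographically. Let $m^{(l)}$ be obtained by inserting $w_{l-1}$ just before $u_{l-1}$. Then $d(m^{(l)})=d(m)+\varepsilon_l$, where $\varepsilon_l$ is the $l$-th basis vector.

The $l$-run containing the first inner letter begins with $u_{l-1}\cdots u_0$, so $\pm m^{(l)}$ is a term of $J_lm$. Every other term arises in one of four ways: by inserting $w_l$ at the same place; by an insertion to the right of the first inner letter; by an insertion in an earlier word; or by an insertion separated from $u_{l-1}\cdots u_0$ by a letter of level $\geq l$. None of these changes $u_0,\dots,u_{l-1}$. Hence
\begin{equation}\label{E:leading}
J_lm=\pm m^{(l)}+\big(\text{monomials $m'$ with $d(m')<d(m)+\varepsilon_l$}\big).
\end{equation}

Call $m$ {\sl primitive} if, for each $1\leq l\leq s$, the word $u_{l-1}$ does not begin with $w_{l-1}$. Every monomial containing an inner letter is obtained from a unique primitive monomial $m$ by inserting $w_{l-1}^{\alpha_l}$ before $u_{l-1}$ for each $l$, with unique $\alpha_1,\dots,\alpha_s\geq0$. By (\ref{E:leading}), the element $J_1^{\alpha_1}\cdots J_s^{\alpha_s}m$ equals that monomial, up to sign and up to monomials with smaller $d$. Each degree is finite dimensional, so these elements form a basis of $L(A^+,B)/L^\loc$. The primitive monomials are thus a basis over $R_s$.
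\end{proof}

\begin{cor}\label{C:ext}
Let $R=R_s\otimes R'$, where $R'$ is a tensor product of algebras $\kk[J']$ on primitive generators of degree $n-2$. Suppose that the action of $R_s$ on $L(A^+,B)$ extends to $R$, with each $J'$ acting by a linear combination of the $t_{aa'}$, $a,a'\in A$. Let $R$ act on $L(A,B)$ through the forgetful map. Then, for all $j\geq1$ and $b<s$, the map
$$\Ext^b_R\big(\kk,\overline L(A^+,B)^{\otimes j}\big)\longrightarrow\Ext^b_R\big(\kk,\overline L(A,B)^{\otimes j}\big)$$
is zero.
\end{cor}

\begin{proof}
By (1) and (2), the map $\overline L(A^+,B)\to\overline L(A,B)$ factors through the $R$-module $M=L(A^+,B)/L^\loc$. By (3), $M$ is free over the connected Hopf algebra $R_s$, and hence so is $M^{\otimes j}$.

The Koszul complex computing $\Ext_{R_s}(\kk,R_s)$ is the tensor product of the $s$ complexes $\kk[J_l]\stackrel{J_l}{\longrightarrow}\kk[J_l]$. Its cohomology is concentrated in degree $s$. So $\Ext^b_{R_s}(\kk,M^{\otimes j})=0$ for $b<s$. The spectral sequence
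$$\Ext_{R'}\big(\kk,\Ext_{R_s}(\kk,-)\big)\Longrightarrow\Ext_R(\kk,-)$$
gives the same vanishing over $R$.
\end{proof}

\section{Two criteria for the triviality of a limit}

In this section $\cD$ is a small $\infty$-category.

\subsection{Diagrams of complexes}

Let $X$ be a connected pointed space, regarded as an $\infty$-groupoid, and let $R=H_*(\Omega X;\kk)$. Given functors $\sigma:\cD\times X\to\cD$ and $N:\cD\to D(\kk)$, the homology of $N$ at $\sigma(d,*)$ is an $R$-module. We denote it by $H_*N(\sigma d)$.

\begin{prop}\label{P:complexes}
Let $N:\cD\to D(\kk)$ be a functor. Suppose that for each $c\geq0$ there are a connected pointed space $X$, functors $\sigma_0,\dots,\sigma_{c+1}:\cD\times X\to\cD$ with $\sigma_0$ the projection, and natural transformations $\sigma_i\to\sigma_{i-1}$, such that the induced maps
$$\Ext_R^b\big(\kk,H_*N(\sigma_id)\big)\longrightarrow\Ext^b_R\big(\kk,H_*N(\sigma_{i-1}d)\big)$$
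vanish for all $d\in\cD$, $1\leq i\leq c+1$ and $b\leq c$. Then $\lim_\cD N=0$.
\end{prop}

\begin{proof}
Represent $\cD$ by a simplicial category and take chains on its mapping spaces. Then $N$ is a dg module over the resulting dg category, and $\lim_\cD N$ is the derived $\rm Hom$ from the constant module $\kk$ to $N$. Let $\Lambda$ be the homology of this dg category. It is a graded linear category, and $H=H_*N$ is a $\Lambda$-module.

The dg module $\kk$ has a resolution with an exhaustive increasing filtration, whose quotients are free and whose $E^1$-term is a free resolution of $\kk$ over $\Lambda$ \cite[section 3]{Kel}. This gives a complete filtration of the derived $\rm Hom$, with $E_2$-term $\Ext_\Lambda(\kk,H)$. A complete filtered complex with zero $E_2$-term is acyclic. So it suffices to prove that $\Ext^c_\Lambda(\kk,H)=0$ for each $c$, in all internal degrees.

Fix $c$ and choose $X$ and the $\sigma_i$ accordingly. The graded category associated to $\cD\times X$ is equivalent to $\Lambda\otimes R$. We get restriction maps
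$$\sigma_i^*:\Ext^c_\Lambda(\kk,H)\longrightarrow\Ext^c_{\Lambda\otimes R}(\kk,\sigma_i^*H)$$
and module maps $\theta_i:\sigma_i^*H\to\sigma_{i-1}^*H$. The transformation $\sigma_i\to\sigma_{i-1}$ acts as the identity on the constant module, so $(\theta_i)_*\sigma_i^*=\sigma_{i-1}^*$.

Consider the first quadrant spectral sequences
$$\Ext^a_\Lambda\big(\kk,\Ext_R^b(\kk,\sigma_i^*H)\big)\Longrightarrow\Ext^{a+b}_{\Lambda\otimes R}(\kk,\sigma_i^*H).$$
By hypothesis $\theta_i$ is zero on the $E_2$-term in total degree $c$. It therefore raises the filtration of $\Ext^c$, which has $c+1$ steps. Hence
$$\sigma_0^*=(\theta_1\cdots\theta_{c+1})_*\,\sigma_{c+1}^*=0.$$
But $\sigma_0^*$ is injective, since the projection $\sigma_0$ has a section. So $\Ext^c_\Lambda(\kk,H)=0$.
\end{proof}

\subsection{Diagrams of spaces}

For a space $Y$ and a commutative ring $K$, let $\Psi_K(Y)$ be the space of maps of $E_\infty$-algebras $C^*(Y;\Z)\to K$. Suppose that $Y$ is connected, nilpotent and of finite type. If $K$ is an algebra over a field $\kk$, then $\Psi_K(Y)$ is also the space of maps of $E_\infty$-$\kk$-algebras $C^*(Y;\kk)\to K$. We use three published results about such $Y$.
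\begin{itemize}
\item The evaluation map $Y\to\Psi_\Q(Y)$ is the rationalization $Y_\Q$ \cite{Sul,BG}.
\item The evaluation map $Y\to\Psi_{\overline{\mathbb F}_p}(Y)$ is the $p$-completion $Y_p$ \cite{Man}.
\item With $\widehat Y=\prod_pY_p$, the space $Y$ is the pullback of $Y_\Q\to(\widehat Y)_\Q\leftarrow\widehat Y$ \cite[chapter VI]{BK}.
\end{itemize}
The remaining corner of this square has a similar description, which underlies Mandell's integral theorem \cite{Man2}. We recall the argument. Let $\Ad=\widehat\Z\otimes\Q$.

\begin{lem}\label{L:adele}
For $Y$ connected, nilpotent and of finite type, there is a natural weak equivalence $(\widehat Y)_\Q\to\Psi_\Ad(Y)$.
\end{lem}

\begin{proof}
Resolving $C^*(Y;\Z)$ by free algebras writes $\Psi_K(Y)$ as a limit of spaces of maps of complexes with target $K$. Hence $\Psi_{\Z_p}(Y)$ is local for mod $p$ homology, and $\Psi_\Ad(Y)$ is local for rational homology. The evaluation maps thus extend naturally to maps $Y_p\to\Psi_{\Z_p}(Y)$. Their product gives $\widehat Y\to\Psi_{\widehat\Z}(Y)\to\Psi_\Ad(Y)$, which factors naturally through $(\widehat Y)_\Q$.

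Let $Y=K(\Z,m)$. Its rational cochains are free on the fundamental class, and evaluation on this class identifies $\Psi_\Ad(Y)$ with $K(\Ad,m)$. The composite $Y_p\to\Psi_{\Z_p}(Y)\to K(\Z_p,m)$ is the standard identification. So our map is a weak equivalence in this case. For $Y=K(\Z/p,m)$ both sides are contractible.

Both functors send principal fibrations to fibrations; for $\Psi_\Ad$ this is the Eilenberg--Moore theorem. Both send highly connected maps to highly connected maps; for $\Psi_\Ad$ this is seen on minimal models. Induction on a principal refinement of the Postnikov tower finishes the proof.
\end{proof}

We write $\widetilde C_*(Y;\kk)$ for the fibre of the augmentation $C_*(Y;\kk)\to\kk$. No base point is needed.

\begin{prop}\label{P:spaces}
Let $\Phi$ be a functor from $\cD$ to connected nilpotent spaces of finite type. Suppose that
\begin{equation}\label{E:tensor}
\lim_\cD\,\widetilde C_*(\Phi;\kk)^{\otimes j}=0\qquad\text{for all }j\geq1
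\end{equation}
and all fields $\kk$. Then $\lim_\cD\Phi$ is contractible. If instead the values of $\Phi$ are rationalizations of such spaces, it is enough to assume (\ref{E:tensor}) for $\kk=\Q$.
\end{prop}

\begin{proof}
Fix a field $\kk$ satisfying (\ref{E:tensor}) and a commutative $\kk$-algebra $K$. We claim that
$$\lim_\cD\Map_{E_\infty}(C^*(\Phi;\kk),K)$$
is contractible.

For a complex $V$ under $\kk$, let $\overline V$ be the cofibre of $\kk\to V$, and let $\mathbb SV$ be the free $E_\infty$-algebra on $V$ with this unit. Call a diagram $V:\cD^{op}\to D(\kk)_{\kk/}$ {\sl negligible} if $\colim\overline V^{\otimes j}=0$ for all $j\geq1$. The diagram $C=C^*(\Phi;\kk)$ is negligible: by finite type, the dual of $\colim\overline C^{\otimes j}$ is the limit in (\ref{E:tensor}).

The complex $\overline{\mathbb SV}$ has a natural exhaustive filtration with quotients $(\overline V^{\otimes i})_{hS_i}$, $i\geq1$. Its tensor powers are therefore built from positive tensor powers of $\overline V$ by extensions and colimits. So $\mathbb SV$ is negligible whenever $V$ is.

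If $V$ is negligible, then $\lim_\cD\Map_{\kk/}(V,K)$ is a fibre of the weak equivalence
$$\Map(\colim V,K)\longrightarrow\Map(\colim\kk,K),$$
and so it is contractible. Finally, the monadic bar construction $C\simeq|\mathbb S^{\bullet+1}C|$ gives
$$\Map_{E_\infty}(C,K)\simeq{\rm Tot}\,\Map_{\kk/}(\mathbb S^\bullet C,K).$$
Limits commute with $\rm Tot$, and the claim follows.

Taking $K=\Q$ proves the last assertion. Taking $K=\Q$, $\overline{\mathbb F}_p$ and $\Ad$, and using lemma \ref{L:adele}, we find that the limits of $\Phi_\Q$, $\widehat\Phi$ and $(\widehat\Phi)_\Q$ are contractible. So is their pullback $\lim_\cD\Phi$.
\end{proof}

\section{The little discs operad is rigid}

\subsection{Extension of maps of species to maps of operads}

Let $\cP$ be a reduced operad and let $\cQ$ be $E_n$ or $E_n^\Q$.

\begin{defn}
A map $f\in\Map_\Inj(\cP,\cQ)$ is {\sl nondegenerate} if there is a map $\beta:S^{n-1}\to\cP(2)$ such that $f\beta:S^{n-1}\to\cQ(2)$ is a weak equivalence when $\cQ=E_n$, or a rational equivalence when $\cQ=E_n^\Q$.
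\end{defn}

\begin{thm}\label{T:main}
Let $n\geq3$. The forgetful map
$$\Map_\Op(\cP,\cQ)\longrightarrow\Map_\Inj(\cP,\cQ)$$
has a contractible fibre over every nondegenerate map.
\end{thm}

The proof occupies the rest of this subsection. By proposition \ref{P:reduction}, we have to show that $\Lift(f,u)$ is contractible for a nondegenerate $f$ and a morphism of forests $u:\Pi\to\Pi'$. Fix $f$, $\beta$ and $u$, and let $\mu\in\cP(2)$ be the value of $\beta$ at the base point. Let $\kk$ be any field if $\cQ=E_n$, and $\kk=\Q$ otherwise. In both cases the degree $\delta$ of $f\beta$ is invertible in $\kk$, and section 2 describes the homology of the fibres of the partial compositions of $\cQ$.

Let $\cD_0$ be the $\infty$-category of pairs $(S,x)$, with $S\in\cT_{\Pi'}$ and $x\in\cP(\Pi',S)$, whose arrows forget points. Then $\Lift(f,u)=\lim_{\cD_0}\Phi_0$, where $\Phi_0(S,x)$ is the fibre of $\cQ(\Pi,S)\to\cQ(S)$ over $f(x|_S)$.

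\begin{sub}{\it Adding a point.}\label{S:add}
Let $v\in\Pi'$ and $\nu\in\cP(2)$, and let $z$ be a new point with parent $v$. For $x\in\cP(\Pi',S)$, replace the factor $x_v\in\cP(\In(v))$ by the composite $\nu(x_v,z)\in\cP(\In(v)\sqcup\{z\})$. This defines an element of $\cP(\Pi',S\sqcup\{z\})$. The construction is continuous in $(x,\nu)$ and natural in $S$. Forgetting $z$ gives back $x$, because $\cP(1)$ is a point.

Let $\cD\subset\cD_0$ be the full subcategory of pairs in which every disc of $\Pi'$ is the parent of a point. Adding one point to each disc, with $\nu=\mu$, gives a functor $\tau:\cD_0\to\cD$ and a natural transformation $\tau\to{\rm id}$. The composite
$$\lim_{\cD_0}\Phi_0\to\lim_\cD\Phi_0\to\lim_{\cD_0}\Phi_0\tau\to\lim_{\cD_0}\Phi_0$$
is homotopic to the identity. So it suffices to prove that $\lim_\cD\Phi_0$ is contractible.
\end{sub}

\begin{sub}{\it Lifting one disc at a time.}
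Number the elements $e_1,\dots,e_q$ of $\Pi$ so that $e_h<e_{h'}$ implies $h<h'$, and put $\Pi_h=\{e_1,\dots,e_h\}$. The map $\cQ(\Pi,S)\to\cQ(S)$ is the composite of the maps
\begin{equation}\label{E:step}
\cQ(\Pi_h,S)\longrightarrow\cQ(\Pi_{h-1},S).
\end{equation}
It is enough to prove the following for each $h$: given a natural lift $g:\cP(\Pi',S)\to\cQ(\Pi_{h-1},S)$ of $f$ over $\cD$, the space of lifts of $g$ through (\ref{E:step}) is contractible.

Put $e=e_h$. In the forest $\Pi_h\sqcup S$, let $A$ be the set of children of $e$, and let $B$ be the set of maximal elements other than $e$. Then (\ref{E:step}) is the product of an identity map with the partial composition
$$\gamma:\cQ(B\sqcup\{e\})\times\cQ(A)\longrightarrow\cQ(A\sqcup B).$$
Let $\bar g$ be the component of $g$ in $\cQ(A\sqcup B)$. The space of lifts of $g$ is $\lim_\cD\Phi$, where $\Phi(S,x)$ is the fibre of $\gamma$ over $\bar g(x)$.

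Suppose first that $u(e')=u(e)$ for some disc $e'<e$. We may take $e'$ to be a child of $e$. Since $u$ preserves incomparability, $e'$ is then the only child of $e$, so $\gamma$ is a homeomorphism and there is nothing to prove.

We may therefore assume that no such $e'$ exists. Then every point with parent $u(e)$ in $\Pi'$ is a child of $e$ in $\Pi$. In particular $A\neq\emptyset$. Adding a point to $u(e)$ as in \ref{S:add} adds it to $A$ and does not change $B$.
\end{sub}

\begin{sub}{\it Inserting collars.}
Fix $c\geq0$ and put $s=c+1$. Consider new points $z_l$ with parent $u(e)$, for $1\leq l\leq(c+1)(s+1)$. Call $z_l$ {\sl fixed} if $s+1$ divides $l$, and {\sl moving} otherwise. Let $X$ be a product of spheres $S^{n-1}$, one for each moving point. The algebra $R=H_*(\Omega X;\kk)$ is a tensor product of polynomial algebras on primitive generators of degree $n-2$, one for each moving point.

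For $0\leq i\leq c+1$, define $\sigma_i:\cD\times X\to\cD$ as follows. Given $(S,x)$ and $\xi\in X$, add the points $z_1,\dots,z_{i(s+1)}$ in this order, as in \ref{S:add}. Use $\nu=\mu$ for a fixed point and $\nu=\beta(\xi_l)$ for a moving point $z_l$. Then $\sigma_0$ is the projection, and forgetting the last $s+1$ points gives natural transformations $\sigma_i\to\sigma_{i-1}$.
\end{sub}

\begin{lem}\label{L:action}
Let $d=(S,x)\in\cD$ and $A_i=A\sqcup\{z_1,\dots,z_{i(s+1)}\}$. Then $H_*(\Phi(\sigma_id);\kk)\cong L(A_i,B)$, compatibly with the transformations $\sigma_i\to\sigma_{i-1}$. The generator of $R$ attached to a moving point $z_l$ acts by zero if $l>i(s+1)$, and otherwise by
$$\delta\sum_{a\in A\sqcup\{z_1,\dots,z_{l-1}\}}t_{az_l}.$$
\end{lem}

\begin{proof}
The first statement is lemma \ref{L:fibre}. The algebra $R$ acts through the map $X\to\cQ(A_i\sqcup B)$ obtained by applying $\bar g$ to $\sigma_i(d,-)$. We need its effect on $\pi_{n-1}$, which is determined by the projections to the spaces $\cQ(\{a,a'\})$ for $a,a'\in A_i\sqcup B$.

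By the definition of $\cD$, we can choose points $p\leq a$ and $p'\leq a'$. On $\cQ(\Pi_{h-1},-)$ the projection to $\cQ(\{a,a'\})$ coincides with the projection to $\cQ(\{p,p'\})$. Since $g$ lifts $f$ and $f$ commutes with restrictions, the map $X\to\cQ(\{a,a'\})$ is homotopic to the composite of $f$ with the restriction
$$X\longrightarrow\cP(\{p,p'\})$$
of $\sigma_i(d,-)$. We compute this restriction from the operad axioms in $\cP$. Suppose that, up to exchanging $a$ and $a'$, the element $a'$ is a moving point $z_l$ and $a\in A\sqcup\{z_1,\dots,z_{l-1}\}$. Then the restriction is $\xi\mapsto\beta(\xi_l)$. In all other cases it is constant. The formula follows.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{T:main}]
Let $j\geq1$ and $N=\widetilde C_*(\Phi;\kk)^{\otimes j}$. By lemma \ref{L:action}, the map $H_*N(\sigma_id)\to H_*N(\sigma_{i-1}d)$ is the forgetful map
$$\overline L(A_i,B)^{\otimes j}\longrightarrow\overline L(A_{i-1},B)^{\otimes j}.$$
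The set $A_i$ is obtained from $A_{i-1}$ by adding $s$ moving points and one fixed point. Up to the unit $\delta$, the corresponding generators of $R$ act by the collars $J_1,\dots,J_s$ of section 2. The other generators act by linear combinations, possibly zero, of the $t_{aa'}$ with $a,a'\in A_{i-1}$.

By corollary \ref{C:ext}, this map is zero on $\Ext^b_R(\kk,-)$ for $b<s$, that is, for $b\leq c$. As $c$ was arbitrary, proposition \ref{P:complexes} gives $\lim_\cD N=0$. This holds for every $j\geq1$ and every admissible field $\kk$. By proposition \ref{P:spaces}, $\lim_\cD\Phi$ is contractible.
\end{proof}

\subsection{Automorphisms and uniqueness of the operad structure}

We denote by $\Aut$ the union of the components of the derived space of self-maps which consist of weak equivalences.

\begin{cor}\label{C:aut}
For $n\geq3$, the forgetful maps
$$\Aut_\Op(E_n)\to\Aut_\Inj(\Conf(\R^n))\quad\text{and}\quad\Aut_\Op(E_n^\Q)\to\Aut_\Inj(\Conf(\R^n)_\Q)$$
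are weak equivalences.
\end{cor}

\begin{proof}
A weak equivalence of species with restrictions is nondegenerate, and a map of operads is a weak equivalence exactly when its underlying map is one. Apply theorem \ref{T:main} with $\cP=\cQ$.
\end{proof}

Thus a homotopy coherent action of a topological group on the diagram of configuration spaces extends uniquely to an action on $E_n$. Moreover, the description of the homotopy groups of $\Aut_\Op(E_n^\Q)$ by Kontsevich's graph complex \cite{FTW} becomes a statement about configuration spaces and their projections alone.

\begin{cor}\label{C:unique}
Let $n\geq3$ and let $\cP$ be a reduced operad. Every weak equivalence $\cP\simeq\Conf(\R^n)$ of species with restrictions underlies a weak equivalence of operads $\cP\simeq E_n$, which is unique up to a contractible choice.
\end{cor}

\begin{proof}
Such a weak equivalence is nondegenerate. Apply theorem \ref{T:main} with $\cQ=E_n$.
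\end{proof}

The restrictions cannot be omitted from these statements. The automorphism of the plain species $E_n$ given by a reflection of $\R^n$ in arity two, and by the identity in all other arities, does not commute with the projections $E_n(3)\to E_n(2)$ on $H_{n-1}$. It therefore does not come from a map of operads.

\end{document}
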